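# Absence of singular spectrum of planar massless Dirac Hamiltonians via nonlinear multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional massless Dirac operator has purely absolutely continuous spectrum away from zero, for every real electric potential in $L^2$ and every magnetic field in $L^1\cap L^{4/3}$. No smallness, symmetry, differentiability or pointwise decay is assumed. The scale-invariant exponent $2$ is sharp, and it lies beyond the Stein–Tomas exponent $3/2$ which governs Schrödinger operators. An explicit condition with an optimal constant also excludes the eigenvalue zero. The proof uses a multiplier built from the density of the solution, together with the Gauss equation of surface theory.

## 1 Introduction

### 1.1 Objectives and state of the art

Low-energy electrons in graphene are described by the operator
$$H(A,V):=\mathcal D_A+V,\qquad \mathcal D_A:=-i\sigma\cdot(\nabla+iA)\qquad\text{in }L^2(\mathbb R^2;\mathbb C^2).$$
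Here $\sigma=(\sigma_1,\sigma_2)$ are Pauli matrices, $V$ is a real electric potential and $B=\partial_1A_2-\partial_2A_1$ is the magnetic field. Electric potentials do not backscatter these particles, which makes them hard to confine. This is known as *Klein tunnelling* [18]. Our objective is to turn this principle into a sharp spectral theorem.

Cossetti, Fanelli and Krejčiřík [8] used the method of multipliers to exclude eigenvalues of Pauli and Dirac operators under weighted smallness conditions. They reach the Dirac operator through its square. They point out that the method does not seem to apply to it directly, and that their Dirac theorem covers neither electric potentials nor dimension two. Virial methods have since been developed further in [3, 9, 13]. Like the classical decay theorems (see [5]), these results rest on weighted conditions centred at a point. For massless operators with radial potentials, see [26].

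The translation-invariant theory is best understood for $-\Delta+V$. Koch and Tataru [20] excluded positive eigenvalues for $V\in L^{(d+1)/2}(\mathbb R^d)$, and Ionescu and Schlag [15] proved the corresponding limiting absorption principle. The exponent comes from the Stein–Tomas theorem and is optimal [14]. Similar counterexamples exist for other kinetic energies [10].

In the plane this exponent is $3/2$, whereas the scale-invariant class for the Dirac operator is $L^2$. By Knapp's example, the boundary values of the free Dirac resolvent at non-zero energies are unbounded from $L^{4/3}$ to $L^4$. Thus the usual perturbation argument does not reach even small potentials in $L^2$. We show that all real potentials in $L^2$ are nevertheless admissible.

### 1.2 The strategy

Let $\rho=|\psi|^2$ be the density of a solution and $T$ its stress tensor. If $B=0$, then
$$\operatorname{div}T=-\rho\nabla V,\qquad 4\det T=|\nabla\rho|^2-\rho\Delta\rho .$$
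These are the Codazzi and Gauss equations of the surface which the spinor represents [11]. The usual method of multipliers tests the first equation with a fixed vector field. We test it with the gradient of a potential generated by $\rho$ itself, and so bound $\int\det T$. The second equation then bounds $\nabla\rho$ in $L^2$, which is the estimate dual to $V\in L^2$.

This is a stationary relative of the interaction Morawetz estimates [7, 24] and of Serre's determinant inequalities [27]. We combine it with a Morrey-type bound in the manner of Perthame and Vega [23]. Large potentials require a weighted version, summed over a family of weights adapted to the solution. The idea of such a family is due to Wolff [30].

### 1.3 The results

Throughout, except in Theorem 1.3, we assume
$$V\in L^2(\mathbb R^2;\mathbb R),\qquad B\in L^1\cap L^{4/3}(\mathbb R^2;\mathbb R).\tag{1.1}$$

**Theorem 1.1 (Absolute continuity).** *The spectrum of $H=H(A,V)$ is $\mathbb R$, and it is purely absolutely continuous in $\mathbb R\setminus\{0\}$. That is,*
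$$\sigma_{\rm p}(H)\subset\{0\},\qquad\sigma_{\rm sc}(H)=\varnothing .$$
*Moreover, for $f\in C_0^\infty$ and compact $I\subset\mathbb R\setminus\{0\}$, the functions $(H-\lambda-i\eta)^{-1}f$ with $\lambda\in I$, $\eta\ne0$ are bounded in $L^2_{\rm loc}$.*

**Theorem 1.2 (Total absence of eigenvalues).** *If in addition*
$$\int_{\mathbb R^2}\big(V^2+2|B|\big)\le4\pi,$$
*then the whole spectrum is purely absolutely continuous. The constant $4\pi$ cannot be increased.*

Since $\mathcal D_A^2$ is the Pauli operator, the latter has no eigenvalues when $\int|B|\le2\pi$. A planar condition of this kind was sought in [8, Sec. 3.2].

**Theorem 1.3 (Sharpness of the exponent).** *For every $p>2$ and $\delta>0$ there is a smooth real $V$ with $\|V\|_p<\delta$ such that $1$ is an eigenvalue of $H(0,V)$.*

The proofs use both dimension two and the vanishing of the mass. Coulomb tails just fail to be square-integrable, so Theorem 1.1 complements the long-range results quoted above.

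### 1.4 Organisation of the paper

Section 2 defines the operator and proves a local estimate. Section 3 develops the method of multipliers. Section 4 excludes rapidly decaying solutions. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.3 in Section 6.

### 1.5 Notations

- $\langle\cdot,\cdot\rangle$ is the *real part* of the Hermitian product of $\mathbb C^2$, and $D(x,r)$ is a disc.
- For symmetric $2\times2$ matrices, $T:S=\operatorname{tr}(TS)$, $|T|^2=T:T$ and $\operatorname{cof}T=(\operatorname{tr}T)I-T$. We write $v^\perp=(-v_2,v_1)$.
- We set $\partial_j^A=\partial_j+iA_j$ and
$$\mathcal E=|\psi|^2+|(\nabla+iA)\psi|^2,\quad Q=V^2+|B|,\quad \varepsilon(R)=\|V\|_{L^2(|x|>R)}+\|Q\|_{L^1(|x|>R)}.$$
- Implicit constants may depend on $(V,B)$, uniformly on compact subsets of the space (1.1).

## 2 Definition of the Hamiltonian and local regularity

### 2.1 The operator

We use the gauge $A=\nabla^\perp\Delta^{-1}B\in L^4$. Multiplication by $V+\sigma\cdot A$ is compact from $H^{1/2}$ to $H^{-1/2}$, with norm $\lesssim\|V\|_2+\|A\|_4$. For non-real $z$, the map $H-z:H^{1/2}\to H^{-1/2}$ is therefore Fredholm of index zero. It is injective by symmetry, hence invertible.

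Consequently $H$ is self-adjoint on $\{\psi\in H^{1/2}:H\psi\in L^2\}$. Its resolvent depends continuously on $(V,B)$ and differs from the free one by a compact operator. In particular $\sigma(H)=\mathbb R$.

### 2.2 Spinor algebra

The matrices $e_k=-i\sigma_k$, $k=1,2,3$, are skew-symmetric for $\langle\cdot,\cdot\rangle$ and obey the quaternion relations. The four vectors $\psi,e_1\psi,e_2\psi,e_3\psi$ are orthogonal and of equal length, and $\mathcal D_A=e_1\partial_1^A+e_2\partial_2^A$. Put
$$t_{jk}=\langle\psi,e_k\partial_j^A\psi\rangle,\qquad J=\langle\partial_1^A\psi,e_3\partial_2^A\psi\rangle .$$
Since $[\partial_1^A,\partial_2^A]=iB$, every smooth $\psi$, and by density every $\psi\in H^1_{\rm loc}$, satisfies
$$\partial_1t_{j1}+\partial_2t_{j2}=\partial_j\langle\psi,\mathcal D_A\psi\rangle-2\langle\mathcal D_A\psi,\partial_j^A\psi\rangle+O(|B||\psi|^2),\tag{2.1}$$
$$\partial_1t_{23}-\partial_2t_{13}=2J+B\langle\psi,\sigma_3\psi\rangle,\tag{2.2}$$
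$$\langle\mathcal D_A\psi,e_k\partial_j^A\psi\rangle=\langle\partial_j^A\psi,\partial_k^A\psi\rangle-J\delta_{jk}\qquad(j,k=1,2).\tag{2.3}$$
If $\mathcal D_A\psi=U\psi+g$ with $U$ real, pairing with the four vectors above gives
$$\begin{aligned}t_{11}+t_{22}&=U|\psi|^2+\langle\psi,g\rangle,& t_{12}-t_{21}&=\langle\psi,e_3g\rangle,\\ t_{23}&=\tfrac12\partial_1|\psi|^2+\langle\psi,e_1g\rangle,& t_{13}&=-\tfrac12\partial_2|\psi|^2-\langle\psi,e_2g\rangle.\end{aligned}\tag{2.4}$$
The potential appears in the first relation only. This is where we use that it is real and scalar.

### 2.3 The local estimate

The following use of Wente's inequality is familiar from the theory of conformal immersions, cf. [22].

**Lemma 2.1.** *Let $|z|\le2$, and let $\psi\in H^1\cap L^\infty$ solve $(\mathcal D_A+V-z)\psi=f$ in $D(x,1)$. Then*
$$\|\psi\|^2_{L^\infty(D(x,1/2))}+\int_{D(x,1/2)}\mathcal E\lesssim\int_{D(x,1)}|\psi|^2+\|f\|^2_{L^4(D(x,1))}.$$

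*Proof.* Let $\zeta$ be a cut-off supported in a small disc on which $\|V\|_2+\|A\|_4\le\delta$. Then $v=\zeta^2\psi$ satisfies $\mathcal D_0v=-Vv+g$, where
$$|g|\le|A||v|+C_\delta|v|^{1/2}|\psi|^{1/2}+|f|.$$
By (2.2) and (2.4) with $A=0$,
$$\Delta|v|^2=4\langle\partial_1v,e_3\partial_2v\rangle-2\sum_{k=1,2}\partial_k\langle v,e_kg\rangle .$$
The first term is a sum of Jacobians. Wente's inequality [29, 6] states that the Dirichlet solution of $\Delta u=\nabla a\cdot\nabla^\perp b$ in a disc obeys $\|u\|_\infty\le C\|\nabla a\|_2\|\nabla b\|_2$. Together with the $W^{1,4}$ estimate for the second term, this gives
$$\|v\|_\infty^2\le C\|\nabla v\|_2^2+C\|v\|_\infty\|g\|_4 .$$
Moreover,
$$\|\nabla v\|_2=\|\mathcal D_0v\|_2\le\delta\|v\|_\infty+C\|g\|_4,\qquad \|g\|_4\le\delta\|v\|_\infty+C_\delta\|v\|_\infty^{1/2}\|\psi\|_2^{1/2}+\|f\|_4 .$$
For small $\delta$ we obtain $\|v\|_\infty+\|\nabla v\|_2\lesssim\|\psi\|_2+\|f\|_4$. A covering argument completes the proof. ∎

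## 3 The method of multipliers: main ingredients

In this section a *solution* is a function $\psi\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$ with
$$\mathcal D_A\psi=(\lambda+i\eta-V)\psi,\qquad\lambda\in\mathbb R,\quad|\eta|\le1 .\tag{3.1}$$
Given a weight $\Omega$ which is the square of a smooth real function, we define
$$\rho=\Omega|\psi|^2,\qquad T_{jk}=\tfrac12\Omega\,(t_{jk}+t_{kj})\quad(j,k=1,2).$$
Note that $|T|\le\Omega\mathcal E$. Quotients by $\rho$ are set to zero where $\rho=0$.

### 3.1 The identities

**Lemma 3.1.** *With $U=\lambda-V$ and $\mathfrak b=|B|\rho+|\eta|\Omega\mathcal E$, we have $\operatorname{tr}T=U\rho$ and*
$$\operatorname{div}T=T\nabla\log\Omega+V\nabla\rho-\nabla(V\rho)+O(\mathfrak b),\tag{3.2}$$
$$UT=\frac{T^2}{\rho}+\frac14\Big(\frac{|\nabla\rho|^2}{\rho}-\Delta\rho+\rho\Delta\log\Omega\Big)I+O(\mathfrak b).\tag{3.3}$$
*If $\eta=0$, the remainder in (3.3) equals $\frac12\Omega B\langle\psi,\sigma_3\psi\rangle I$.*

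*Proof.* First let $\Omega=1$, and use (2.4) with $g=i\eta\psi$. Then $\langle\psi,g\rangle=0$. The other terms containing $g$ are $O(|\eta|\rho)$, and their gradients are $O(|\eta|\mathcal E)$. Thus (2.1) gives (3.2), and (2.2) gives
$$J=\tfrac14\Delta\rho-\tfrac12B\langle\psi,\sigma_3\psi\rangle+O(|\eta|\mathcal E).$$
Expanding $\partial_j^A\psi$ in the frame $\psi,e_1\psi,e_2\psi,e_3\psi$, we find
$$\langle\partial_j^A\psi,\partial_k^A\psi\rangle=\frac1\rho\Big(\tfrac14\partial_j\rho\,\partial_k\rho+\sum_{l=1}^3t_{jl}t_{kl}\Big)=\frac{(T^2)_{jk}}\rho+\frac{|\nabla\rho|^2}{4\rho}\delta_{jk}+O(|\eta|\mathcal E).$$
Both sides vanish almost everywhere on $\{\psi=0\}$. Inserting the last two formulae in (2.3) yields (3.3). The general case follows by multiplying by $\Omega$ and using the Leibniz rule. ∎

We record two consequences. The Cayley–Hamilton theorem turns (3.3) into the Gauss equation
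$$4\det T=|\nabla\rho|^2-\rho\Delta\rho+\rho^2\Delta\log\Omega+O(\rho\,\mathfrak b).\tag{3.4}$$
For $\lambda=1$, set $P=T^2/\rho+VT+\big(\frac12V^2\rho+\frac{|\nabla\rho|^2}{4\rho}\big)I$. Completing a square and using $\operatorname{tr}T=(1-V)\rho$, we obtain
$$\begin{gathered}T=P-\tfrac14(\Delta\rho-\rho\Delta\log\Omega)I+O(V^2\rho+\mathfrak b),\\ P\ge\frac{T^2}{2\rho},\qquad \rho\le\frac{4|T|^2}{\rho}+2V^2\rho .\end{gathered}\tag{3.5}$$
In particular $\rho+|T|\lesssim\operatorname{tr}P+V^2\rho$.

### 3.2 The crucial estimate

Fix $\tau_0>0$. Let $\Omega=e^h\zeta^2$, where $\zeta\in C_0^\infty$ satisfies $0\le\zeta\le1$, $|\nabla\zeta|\le1$, and $h$ is smooth with
$$\tau/2\le|\nabla h|\le\tau,\qquad|\nabla^2h|\le\gamma\tau\quad\text{on }\mathbb R^2,\qquad 0\le\gamma\le\tau\le\tau_0,\quad\tau>0.\tag{3.6}$$
Let $\psi$ be a solution with $\lambda=1$ in a unit neighbourhood of $\operatorname{supp}\zeta$. Put $\ell=1+1/\tau$ and $\zeta^*(x)=\sup_{D(x,1)}(|\nabla\zeta|+|\nabla^2\zeta|)$, and define
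$$\mathfrak e=|V||\nabla\rho|+Q\rho+e^h\big(\zeta^*+(\gamma+|\eta|)\zeta^2\big)\mathcal E,\qquad Z=\int\mathfrak e,$$
$$N_r=\sup_{x,\;r'\ge r}\frac1{r'}\int_{D(x,r')}(\rho+|T|),\qquad M=N_1+\|\rho\|_\infty .$$

**Proposition 3.2.** *With constants depending only on $\tau_0$, $V$ and $B$,*
$$M\lesssim N_\ell+Z,\qquad\|\rho\|_4^2\lesssim M\|\nabla\rho\|_2,\tag{3.7}$$
$$\|\nabla\rho\|_2^2\lesssim(M+Z)Z+\|V\rho\|_{4/3}\|\rho\|_4 .\tag{3.8}$$

*Proof.* Write $\kappa=\nabla h$ and $q=V\rho$. By Lemma 3.1,
$$\operatorname{tr}T=\rho-q,\qquad\operatorname{div}T=T\kappa+F-\nabla q,\qquad|F|\lesssim\mathfrak e .\tag{3.9}$$
Also $|\rho\Delta\log\Omega|\lesssim\mathfrak e$, so that $T=P-\frac14\Delta\rho\,I+O(\mathfrak e)$.

**• Step one: linear multipliers.** Place the origin at an arbitrary point. Let $1\le r\le\ell$ and $a=\sqrt{r^2+|x|^2}$. Let $\chi$ be a standard cut-off equal to $1$ on $D(0,\ell)$ and supported in $D(0,2\ell)$.

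We have $|q|/a\le V^2\rho+\rho/a^2$ and $\int\rho/a^2\lesssim N_r/r$. Testing (3.9) with $\chi Y$ therefore gives
$$\Big|\int\chi\,T:\nabla Y\Big|\lesssim N_\ell+Z+N_r/r\qquad\text{whenever }|Y|+a|\nabla Y|\lesssim1 .\tag{3.10}$$
Choose $Y=\nabla a$ and integrate the term $\Delta\rho$ by parts. This yields
$$\int\chi\,P:\nabla^2a\lesssim N_\ell+Z+N_r/r .\tag{3.11}$$
The function $a$ is convex, and $\nabla^2a\ge I/(3r)$ on $D(0,r)$. Hence $N_r\le C(N_\ell+Z+N_r/r)$ for all $r\ge1$. Taking $r=2C$ and using $N_1\le rN_r$, we get $N_1\lesssim N_\ell+Z$. Lemma 2.1 gives $\|\rho\|_\infty\lesssim N_1+Z$. This proves the first part of (3.7).

Next, the Poincaré inequality gives $\rho\lesssim r\,\mathcal M|\nabla\rho|+M/r$ for every $r>0$, where $\mathcal M$ is the maximal operator. So $\rho^2\lesssim M\,\mathcal M|\nabla\rho|$, which proves the second part of (3.7).

**• Step two: a flux bound.** Define
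$$\Gamma(x)=\frac1{4\pi}\log\frac{\ell^2+|x|^2}{1+|x|^2}.$$
Then $-\Delta\Gamma=\varphi-\ell^{-2}\varphi(\cdot/\ell)$, where $\varphi=\pi^{-1}(1+|x|^2)^{-2}$ is a probability mixture of Gaussians. Thus convolution with $\Gamma$ has a symbol between $0$ and $|\xi|^{-2}$. We claim that
$$\|\Gamma*\operatorname{div}\operatorname{cof}T\|_\infty+\tau\|\Gamma*|T|\|_\infty+\||\nabla\Gamma|*|q|\|_\infty\lesssim M+Z .\tag{3.12}$$
Take $r=1$ in Step one. The second term is bounded by the definition of $M$, and the third because $|\nabla\Gamma|\lesssim1/a$. For the first, note that
$$\nabla\Gamma=-\frac{\chi\,x}{2\pi a^2}+O\Big(\frac{\ell}{\ell^2+|x|^2}\Big),\qquad \Big(\operatorname{cof}T\,\frac x{a^2}\Big)_k=2\,\partial_ka\;T:\nabla^2a-T:\nabla(\partial_ka\,\nabla a).$$
The remainder in $\nabla\Gamma$ contributes $O(M)$. The last term is covered by (3.10). In the term before it we insert $T=P-\frac14\Delta\rho\,I+O(\mathfrak e)$, integrate $\Delta\rho$ by parts, and use (3.11) with $P:\nabla^2a\ge0$. This proves (3.12).

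**• Step three: the nonlinear multiplier.** Let $\Phi=(-\Delta+|\kappa|^2)^{-1}\rho$, and let $G$ be the kernel of $(-\Delta+\tau^2)^{-1}$. Then
$$\Phi=G*\big(\rho+(\tau^2-|\kappa|^2)\Phi\big),\qquad 0\le\tau^2-|\kappa|^2\le\tfrac34\tau^2 .$$
Since $\|G\|_1=\tau^{-2}$, $\|\nabla G\|_1\lesssim\tau^{-1}$ and $\|G*\rho\|_\infty\lesssim M/\tau$, it follows that
$$\tau\|\Phi\|_\infty\lesssim M,\qquad\tau^2\|\Phi\|_4+\tau\|\nabla\Phi\|_4+\|\Delta\Phi\|_4\lesssim\|\rho\|_4 .\tag{3.13}$$
Moreover $|\nabla G-\nabla\Gamma|\lesssim|x|^{-1}(1+|x|^2)^{-1}+\ell(\ell^2+|x|^2)^{-1}$, so $\nabla\Phi=\Gamma*\nabla\rho+O(M)$. By (3.9), $\nabla\rho=F+T\kappa+\operatorname{div}\operatorname{cof}T$. Hence (3.12) gives
$$\nabla\Phi=\Gamma*F+O(M+Z).\tag{3.14}$$

The matrix $K=-\nabla^2\Phi+\Phi\,\kappa\otimes\kappa$ has trace $\rho$, so $T^\circ=T-\operatorname{cof}K+\frac q2I$ is traceless. Computing $\det(T-\operatorname{cof}K)$ in two ways, we find
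$$\det T=T:K-\det K+\tfrac14q^2-\tfrac12|T^\circ|^2 .\tag{3.15}$$
We estimate the integrals of the four terms.

Testing (3.9) with the multiplier $\nabla\Phi-\Phi\kappa$ gives
$$\int T:K=\int F\cdot(\nabla\Phi-\Phi\kappa)+\int q\operatorname{div}(\nabla\Phi-\Phi\kappa)-\int\Phi\,T:\nabla\kappa .$$
By (3.13) and (3.14), this equals
$$\int F\cdot\Gamma*F+O\big((M+Z)Z+\|q\|_{4/3}\|\rho\|_4\big).$$

Since $\int\det\nabla^2\Phi=0$ and $\tau\int\Phi|\nabla\Phi|\lesssim\int\Phi\rho$,
$$\int\det K=\int(\kappa^\perp\cdot\nabla\Phi)^2+\int\Phi\nabla\Phi\cdot\operatorname{div}(\kappa^\perp\otimes\kappa^\perp)\ge-C\gamma\tau\int\Phi\rho\ge-CMZ .$$

Clearly $\int q^2\le MZ$.

Finally, $\operatorname{div}T^\circ=F+F'$, where $F'=T\kappa-\frac12\nabla q-\operatorname{div}(\Phi\,\kappa^\perp\otimes\kappa^\perp)$. By (3.12), (3.13) and $\|\nabla\Gamma\|_1\lesssim\ell$, we have $\|\Gamma*F'\|_\infty\lesssim M+Z$. A traceless symmetric matrix $S$, real or complex, satisfies $|S\xi|^2=\frac12|S|^2|\xi|^2$ for $\xi\in\mathbb R^2$. Therefore Plancherel's theorem gives
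$$\frac12\int|T^\circ|^2\ge\int(F+F')\cdot\Gamma*(F+F')\ge\int F\cdot\Gamma*F-C(M+Z)Z .$$

The two occurrences of $\int F\cdot\Gamma*F$ cancel in (3.15), so $\int\det T$ is bounded above by a multiple of the right-hand side of (3.8). On the other hand, $\int\det T=\frac12\|\nabla\rho\|_2^2+O(MZ)$ by (3.4). ∎

The norm $\|T\kappa\|_1$ does not appear in $Z$. This is essential in the next section.

## 4 Absence of rapidly decaying solutions

**Theorem 4.1.** *Let $\psi\in H^1_{\rm loc}\cap L^\infty$ solve $(\mathcal D_A+V)\psi=\psi$ in $\mathbb R^2$ and decay faster than any power of $|x|$. Then $\psi=0$.*

By Lemma 2.1, all moments of $\mathcal E$ are finite, which justifies the integrations by parts below. We distinguish two cases.

### 4.1 Case $e^{\tau_1|x|}\psi\notin L^2$ for some $\tau_1>0$

We derive a contradiction. Fix $\beta=e^{-4\tau_1}/11$, and then a small $c>0$ depending on $\beta$. The parameter $m$ below tends to infinity, and no constant depends on it.

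**• Step one: the weights.** There are arbitrarily large integers $m$ with $\int_{m<|x|<m+1}|\psi|^2\ge e^{-3\tau_1m}$. Put $b=\beta m$ and $\Lambda=\sqrt{b^2+|x|^2}$. The measure $\Lambda^{m-1}|\psi|^2dx$ has total mass at least $m^{m-1}e^{-3\tau_1m}$, while the mass of $D(0,10b)$ is at most $(11b)^{m-1}\|\psi\|_2^2$. After a rotation of coordinates, a fixed fraction of its mass therefore lies in $\{x_1\ge0.9\Lambda\}$.

For $|s|\le1/10$ define
$$y=x_2/\Lambda,\qquad\Lambda_s=\Lambda\,e^{c(x_1/\Lambda+sy)},\qquad h_s=m\log\Lambda_s .$$
We have $|\nabla h_s|\lesssim m/\Lambda\le1/\beta$ and $|\nabla^2h_s|\lesssim m/\Lambda^2$. Also $|\nabla h_s|\approx m/\Lambda$ for $|x|\ge b/4$.

Divide the plane into the sets $S_k=\{k\le my<k+1\}$, with integers $|k|\le m$, and put
$$n_k=m\int_{S_k}\frac{e^{h_0}|\psi|^2}{\Lambda},\qquad n(s)=\max_kn_ke^{csk}.$$
The function $\log n$ is convex, with Lipschitz constant $cm$. The quantity $x_1/\Lambda+sy$ is at most $0.6$ on $\{x_1\le\Lambda/2\}$ and at least $0.8$ on $\{x_1\ge0.9\Lambda\}$. Hence
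$$\int_{x_1\le\Lambda/2}\frac{e^{h_s}|\psi|^2}\Lambda\lesssim e^{-cm/5}\int\frac{e^{h_s}|\psi|^2}\Lambda\lesssim e^{-cm/5}n(s).\tag{4.1}$$

**• Step two: selection.** Divide $[-1/10,1/10]$, from left to right, into intervals $[s_j-\theta_j,s_j+\theta_j]$ with
$$\log n(s_j+\theta_j)+\log n(s_j-\theta_j)-2\log n(s_j)=1,$$
allowing "$\le1$" for the last one. There are $O(m)$ intervals, and $\sum\theta_j=1/10$. Let $\rho_j,T_j$ correspond to the weight $\Omega_j=e^{h_{s_j}}/n(s_j)$, and put
$$Z_j=\int\big(|V||\nabla\rho_j|+Q\rho_j\big).$$

Let $k_j$ attain the maximum in $n(s_j)$. Then $\log n(s_j\pm\theta_j)\le\log n(s_j)\pm c\theta_jk_j+1$. Consequently
$$\int_{S_{k_j}}\frac{m\rho_j}\Lambda\approx1,\qquad\int_{S_k}\frac{m\rho_j}\Lambda\lesssim e^{-c\theta_j|k-k_j|},\qquad\int\frac{m\rho_j}\Lambda\lesssim\frac1{\theta_j}.\tag{4.2}$$

We also have the pointwise bounds
$$\sum_j\rho_j\lesssim\max_j\rho_j,\qquad\sum_j|\nabla\rho_j|\lesssim\max_j|\nabla\rho_j| .\tag{4.3}$$
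To see this, let $f$ be the sum of $\log n$ and any convex function on an interval. Among the points $s_j$ in that interval, let $s_{j_0}$ minimise $f$. Then $f$ is non-decreasing beyond $s_{j_0+1}$, and the choice of the intervals gives $f(s_{j+1})\ge f(s_j)+1$ for $j\ge j_0+2$. The symmetric statement holds on the left. Thus $\sum e^{-f(s_j)}\le C\max e^{-f(s_j)}$.

At a fixed point $x$, the function $h_s$ is affine in $s$, which gives the first bound. Each component of $\nabla(e^{h_s}|\psi|^2)$ is $e^{h_s}$ times an affine function of $s$. Its modulus is log-concave on either side of its zero, which gives the second bound.

**• Step three: a Carleman estimate.** We drop the index $j$ and claim that
$$\int\frac{\rho+|T|}\Lambda+\int\frac\Lambda m\,\frac{|T\nabla h_s|^2}{\rho}\lesssim Z .\tag{4.4}$$
Testing (3.2) with $\nabla\Lambda_s$ gives $\int\mathcal A:T\lesssim Z+\int\rho/\Lambda^2$, where
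$$\mathcal A=\Lambda_s^{-1}\big[\nabla^2(\Lambda_s^2/2)+(m-1)\nabla\Lambda_s\otimes\nabla\Lambda_s\big]\ge\frac I{4\Lambda}+\frac\Lambda{4m}\nabla h_s\otimes\nabla h_s .$$
Here we used $\nabla^2(\Lambda_s^2/2)=I+O(c)$. Since $\Delta\log\Lambda\ge0$, we have, with absolute constants,
$$\operatorname{tr}\mathcal A\le Cm/\Lambda,\qquad|\Delta\operatorname{tr}\mathcal A|\le Cm/\Lambda^3,\qquad\Delta h_s\ge-Ccm/\Lambda^2 .$$
Inserting (3.5), we obtain
$$\int\mathcal A:\frac{T^2}{2\rho}\le C'Z+\big(Cc\beta^{-2}+o(1)\big)\int\frac\rho\Lambda .$$
For small $c$, the last term is absorbed by means of the last inequality in (3.5). This proves (4.4).

**• Step four: the lower bound $Z_j\gtrsim\theta_j$.** By (4.2), (4.4) and the Schwarz inequality,
$$\|T_j\nabla h_{s_j}\|_1\lesssim(Z_j/\theta_j)^{1/2}.$$
Let $v=\frac\Lambda m\nabla^\perp h_{s_j}$. Then $|v|+\Lambda|\nabla v|\lesssim1$ and $\Lambda\,v\cdot\nabla y=x_1/\Lambda+O(c)$. Moreover,
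$$T_jv=(\operatorname{tr}T_j)v-(\operatorname{cof}T_j)v=(1-V)\rho_jv+O\Big(\frac\Lambda m|T_j\nabla h_{s_j}|\Big).$$
Test (3.2) with $\tanh(my-k_j)\,v$. The leading terms containing $V\rho_j$ cancel, and with (4.4) there remains
$$\int\frac{m\rho_j\,v\cdot\nabla y}{\cosh^2(my-k_j)}\lesssim Z_j+(Z_j/\theta_j)^{1/2}.$$
On $\{x_1>\Lambda/2\}$ we have $v\cdot\nabla y\ge1/(4\Lambda)$. The complement contributes $O(me^{-cm/5})$ by (4.1). By (4.2), the left-hand side is thus bounded below by a positive constant. Hence $Z_j\gtrsim\theta_j$, and
$$\mathcal Z:=\sum_jZ_j\gtrsim1 .\tag{4.5}$$

**• Step five: the upper bound.** Choose cut-offs with $\sum_\nu\zeta_\nu^2=1$ on $\{|x|\ge b/2\}$. We take $\zeta_\nu$ supported in $D(x_\nu,c_1|x_\nu|)$, with $|x_\nu|\ge b/2$ and $|\nabla^k\zeta_\nu|\lesssim|x_\nu|^{-k}$, so that the doubled discs have bounded overlap.

If the constant $c_1$ is small, interpolation with the tangent plane at $x_\nu$ extends $\log\Omega_j$ from the doubled disc to a function satisfying (3.6), with $\tau\approx m/|x_\nu|$ and $\gamma\approx1/|x_\nu|$. So Proposition 3.2 applies to $\rho_{j\nu}=\zeta_\nu^2\rho_j$. Its quantities are controlled as follows.

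- By Lemma 2.1 and (4.4), $\sum_\nu Z_{j\nu}\lesssim Z_j+\int\rho_j/\Lambda\lesssim Z_j$.
- Inside the doubled disc, a disc of radius $r\ge\ell$ meets $O(\tau r)$ of the sets $S_k$. By (4.2), each carries $\rho_j$-mass $O(1/\tau)$ there. With Lemma 2.1, this gives $N_\ell\lesssim1$.

Hence $M_{j\nu}\lesssim1+\mathcal Z$. Put $X^2=\sum_{j,\nu}\|\nabla\rho_{j\nu}\|_2^2$. By (4.3), Hölder's inequality and (3.7),
$$\sum_{j,\nu}\|V\rho_{j\nu}\|_{4/3}\|\rho_{j\nu}\|_4\lesssim\big\|V\sup_{j,\nu}\rho_{j\nu}\big\|_{4/3}\Big(\sum_{j,\nu}\|\rho_{j\nu}\|_4^4\Big)^{1/4}\lesssim\Big(\sum_{j,\nu}\|\rho_{j\nu}\|_4^4\Big)^{1/2}\lesssim(1+\mathcal Z)X .$$
Summing (3.8) now gives $X\lesssim1+\mathcal Z$.

The disc $D(0,b/2+1)$ lies in $\{x_1\le\Lambda/2\}$. By Lemma 2.1 and (4.1), the disc $D(0,b/2)$ therefore contributes $O(m^2e^{-cm/5})$ to $\mathcal Z$. Using (4.3) outside it, we conclude that
$$\mathcal Z\lesssim\varepsilon(b/2)\big(X+\sup_{j,\nu}M_{j\nu}\big)+o(1)\lesssim\varepsilon(b/2)(1+\mathcal Z)+o(1).$$
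Thus $\mathcal Z\to0$ as $m\to\infty$, contradicting (4.5).

### 4.2 Case $e^{\tau|x|}\psi\in L^2$ for all $\tau$

Here the half-space argument of Kenig, Ruiz and Sogge [19] suffices. For $\tau\ge1$, let $\xi_\pm=(0,\pm\sqrt{1+\tau^2})$. Then
$$\big||\xi|^2-1-\tau^2+2i\tau\xi_1\big|\ge2^{-1/2}|\xi-\xi_+||\xi-\xi_-| .$$
So the inverse of the symbol of $e^{\tau x_1}(\mathcal D_0-1)e^{-\tau x_1}$ is $O(\sum_\pm|\xi-\xi_\pm|^{-1})$, which is bounded in $L^{2,\infty}$ uniformly in $\tau$. The Hausdorff–Young and Hölder inequalities in Lorentz spaces give
$$\|e^{\tau x_1}u\|_{L^{4,2}}\le C\|e^{\tau x_1}(\mathcal D_0-1)u\|_{L^{4/3,2}}.\tag{4.6}$$

Suppose $\psi\ne0$, and let $t_0\le\infty$ be the supremum of $x_1$ on its support. Choose $t<t'<t_0$ such that $\int_SQ$ is small on $S=\{t<x_1<t_0\}$. The potential $A'=\nabla^\perp\Delta^{-1}(1_SB)$ is small in $L^{2,\infty}$, and $A-A'=\nabla\varphi$ on $S$ for some real $\varphi$.

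Let $u=\chi(x_1)e^{i\varphi}\psi$, where $\chi=0$ near $(-\infty,t]$ and $\chi=1$ on $[t',\infty)$. Then
$$|(\mathcal D_0-1)u|\le(1_S|V|+|A'|)|u|+|\chi'||\psi| .$$
The first term is absorbed in (4.6). Hence $e^{\tau(x_1-t')}u$ stays bounded in $L^{4,2}$ as $\tau\to\infty$. So $\psi=0$ for $x_1>t'$, contradicting the definition of $t_0$. This concludes the proof of Theorem 4.1. ∎

## 5 Absence of singular spectrum

### 5.1 An exterior estimate

**Lemma 5.1.** *There is $R_0$ with the following property. Let $R\ge R_0$, and let $\psi$ be a solution with $\lambda=1$ in $\{|x|>R/2\}$, with $\int\mathcal E<\infty$. Put $\mu(R)=R^{-1}\int_{R<|x|<4R}|\psi|^2$ and $E=|\eta|\int\mathcal E$. Then*
$$\sup_{|x|>3R}|\psi|^2\lesssim\mu(R)+E,\qquad\mu(6R)\lesssim\big(\varepsilon(R)+R^{-1}\big)\mu(R)+E .$$

*Proof.* Let $\zeta$ be a standard cut-off equal to $1$ on $\{3R<|x|<R'\}$ and supported in $\{2R\le|x|\le2R'\}$. Apply Proposition 3.2 with $h=\tau x_1$ and $\gamma=0$, and let $\tau\to0$. Then $N_\ell\to0$, and we obtain
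$$M+\|\nabla\rho\|_2\lesssim Z\lesssim\varepsilon(R)\big(M+\|\nabla\rho\|_2\big)+\mu(R)+E+\frac1{R'}\int\mathcal E .$$
Absorb the first term on the right and let $R'\to\infty$. In $\{|x|>3R\}$, the supremum of $|\psi|^2$, its Morrey norm and the $L^2$ norm of its gradient are then all $\lesssim\mu(R)+E$.

Next take $\Omega=1$, and test (3.2) with $\nabla a$. Here $a$ is convex and radial, vanishes on $D(0,3R)$, and satisfies $|\nabla^ka|\lesssim|x|^{1-k}$ everywhere and $\nabla^2a\gtrsim I/R$ on $\{6R<|x|<24R\}$. By (3.5),
$$\mu(6R)\lesssim\int_{|x|>3R}\Big(|V||\nabla\rho|+Q\rho+\frac\rho{|x|^2}\Big)+E .$$
The three bounds just proved give the second assertion. ∎

### 5.2 Proof of Theorem 1.1

By [25, Thm. XIII.19], it is enough to prove the resolvent bound. Suppose it fails along $\lambda_n+i\eta_n$. Then $\eta_n\to0$, and we may assume $\lambda_n\to\lambda\ne0$.

For each $n$, replace $(V,B)$ by a sufficiently close pair in $C_0^\infty$, and dilate by $\lambda_n$. This produces pairs $(V_n,B_n)$ converging in the space (1.1), and smooth functions $\psi_n\in H^1$ with
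$$(H(A_n,V_n)-1-i\eta_n')\psi_n=f_n,\qquad\eta_n'\to0 .$$
Take $R\ge R_0$ large and normalise so that $\|\psi_n\|_{L^2(D(0,5R))}=1$. Then the $f_n$ are supported in $D(0,R/2)$ and $\|f_n\|_4\to0$.

By symmetry of the operator, $|\eta'_n|\,\|\psi_n\|_2^2\le\int|f_n||\psi_n|\to0$. Lemma 2.1 then gives $E_n\to0$. By Lemmas 2.1 and 5.1, the sequence $\psi_n$ is bounded in $L^\infty\cap H^1_{\rm loc}$. A subsequence converges locally to a *non-zero* solution $\psi$ of the limiting equation, with energy $1$ and no source.

Iterating Lemma 5.1 and letting $n\to\infty$, we get
$$\sup_{|x|>3\cdot6^kR}|\psi|^2\lesssim\delta_0\delta_1\cdots\delta_{k-1},\qquad\text{where }\delta_i\to0 .$$
So $\psi$ decays faster than any power, contradicting Theorem 4.1. ∎

### 5.3 Proof of Theorem 1.2

The argument is a planar version of those of Bär [4] and of Aharonov and Casher [1]. Let $H\psi=0$ with $\psi\ne0$. Then $\psi=(H-i)^{-1}f$ with $f=-i\psi\in L^2\cap L^4$. Approximating $V,B,f$ by smooth functions and using Lemma 2.1, we see that $\psi\in H^1_{\rm loc}\cap L^\infty$.

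Take $\Omega=1$ and $W=V^2+2|B|$. We have $4\det T\le(\operatorname{tr}T)^2=V^2\rho^2$. So the Gauss equation, with the explicit remainder from Lemma 3.1, gives $\Delta\rho\ge|\nabla\rho|^2/\rho-W\rho$. Hence $\Delta\log(\rho+\delta)\ge-W$ for every $\delta>0$.

A decreasing limit of subharmonic functions is either identically $-\infty$ or subharmonic. Therefore $\log\rho\in L^1_{\rm loc}$ and $\Delta\log\rho\ge-W$. Since $\int W\le4\pi$, the mean of $\log\rho$ over $\{|x|=r\}$ is at least $-2\log r-C$ for large $r$. By Jensen's inequality, $\rho$ is not integrable, a contradiction.

For optimality, let $V=0$ and $0\le B\in C_0^\infty$ with $\int B>2\pi$. Then $(0,e^{-\Delta^{-1}B})$ is a square-integrable zero mode [1]. ∎

## 6 Sharpness of the exponent: proof of Theorem 1.3

We use thin circular waveguides whose radius is about the cube of their width, a scaling familiar from [28]. As in the construction of Loss and Yau [21], the spinor is chosen first and the potential is read off from it. In this section $\mathcal D=\mathcal D_0$.

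### 6.1 A waveguide

Let $w$ be large and $L=(\log w)^2$. Choose $k\in\mathbb Z+\frac12$ with $k\approx w^3L^2$, and put $R=k/(1+\frac1{2w^2})$. In polar coordinates, consider
$$\phi=r^{-1/2}u(r)\Big(\cos\big(\tfrac\pi4+\tfrac{\beta(r)}2\big)e^{i(k-1/2)\vartheta},\ i\sin\big(\tfrac\pi4+\tfrac{\beta(r)}2\big)e^{i(k+1/2)\vartheta}\Big).$$
It solves $\mathcal D\phi=U(r)\phi$ provided that
$$\beta'=2U-\frac{2k}r\cos\beta,\qquad(\log u)'=-\frac kr\sin\beta .$$

For $U=1$, $|r-R|\le2wL$ and $|\beta|\le2/w$, the first equation reads $\beta'=\beta^2-(1+o(1))w^{-2}$. The interval $[-\frac2w,-\frac1{2w}]$ is invariant forwards, and $[\frac1{2w},\frac2w]$ is invariant backwards. So each contains a solution.

Use the negative solution for $r<R-w/2$ and the positive one for $r>R+w/2$, and join them with a cut-off. Define $U$ and $u$ by the two equations, with $|\phi|=1$ at $r=R$. Then $1-U=O(w^{-2})$ is supported inside the *core* $\{|r-R|<w\}$, and
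$$|\phi|\approx1\ \text{ for }|r-R|\le4w,\qquad|\partial^\alpha\phi|\lesssim_\alpha|\phi|\lesssim e^{-|r-R|/(4w)}.$$
Cutting $\phi$ off in $\{wL<|r-R|<2wL\}$ produces an error $f=(\mathcal D-U)\phi$ which is $O(w^{-\infty})$ with all its derivatives.

### 6.2 An approximate eigenfunction

Take $w_1$ large and $w_{j+1}=w_j^4$. Let $\phi_j$, $V_j=1-U_j$, $f_j$ and the cores $C_j$ be as above, centred at distance $R_j+3w_j$ from the origin. With $D_j=D(0,w_j)$, we have
$$|\phi_j|\approx1\ \text{ and }\ V_j=f_j=0\ \text{ on }D_j,\qquad\operatorname{supp}\phi_j\subset\tfrac12D_{j+1}.$$
For a large fixed $N$, put $\epsilon_j=w_j^{-N}$, $\psi=\sum\epsilon_j\phi_j\in H^1$ and $V^\circ=\sum V_j$. Then
$$\|V^\circ\|_p^p\lesssim\sum_jw_j^{4-2p}(\log w_j)^4\longrightarrow0\quad\text{as }w_1\to\infty,$$
and
$$g:=(\mathcal D+V^\circ-1)\psi=\sum_jg_j,\qquad g_j=\epsilon_jf_j+V_j\sum_{i>j}\epsilon_i\phi_i .$$

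On $D_{j+1}\setminus D_j$ we have $\psi=\epsilon_j\phi_j+\epsilon_{j+1}\phi_{j+1}+O(\epsilon_{j+2})$. Outside $C_j$, the complex lines spanned by $\phi_j$ and $\phi_{j+1}$ make an angle $\gtrsim1/w_j$, because $|\beta_j|\ge1/(2w_j)$ while $|\beta_{j+1}|\le2/w_{j+1}$. So $|\psi|\gtrsim w_j^{-1}(\epsilon_j|\phi_j|+\epsilon_{j+1})$ there. It follows that
$$|\psi|\approx\epsilon_j\ \text{ on }C_j,\qquad|\psi|\gtrsim\frac{\epsilon_{j+1}}{w_j}\ \text{ and }\ |\partial^\alpha\psi|\lesssim_\alpha w_j|\psi|\ \text{ on }D_{j+1}.\tag{6.1}$$
In particular $|\nabla\psi|\lesssim(w_1+|x|)|\psi|$, and $|g|/|\psi|\to0$ in $L^p$ as $w_1\to\infty$.

### 6.3 Correction to an exact eigenfunction

Identify $\mathbb C^2$ with the quaternions, so that the $e_k$ act by left multiplication. The Weierstrass form [11]
$$\omega[\psi]=\bar\psi\,(e_1dx_2-e_2dx_1)\,\psi$$
takes values in the imaginary quaternions, and $d\omega[\psi]=2\operatorname{Im}(\bar\psi\,\mathcal D\psi)\,dx$. Thus a nowhere vanishing spinor solves a Dirac equation with a real scalar potential if and only if its form is closed.

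**• Closing the form.** We have $d\omega[\psi]=\sum_j2\operatorname{Im}(\bar\psi g_j)\,dx$, and the $j$-th term is supported in $D_{j+1}\setminus D_j$. Each term has integral zero by Stokes' theorem. Indeed, on $\partial D_j$ the spinor $\psi$ equals $\sum_{i\ge j}\epsilon_i\phi_i$, which solves $\mathcal D\phi=\phi$ in $D_j$.

The part coming from $f_j$ is $O(w_j^{-\infty})$. The other part is $O(\epsilon_j\epsilon_{j+1})$ and supported in $C_j$. Transferring a bump of size $O(w_j^{-\infty})$ supported in $C_j$, we make both integrals zero. We then integrate successively in Cartesian coordinates for the first part, and in polar coordinates for the second. This gives $2\operatorname{Im}(\bar\psi g_j)\,dx=d(\alpha_j'+\alpha_j'')$, where

- $\alpha_j'$ is supported in $D_{j+1}$ and is $O(w_j^{-\infty})$ in $C^2$;
- $\alpha_j''$ is supported in $C_j$ and is $O(w_j^{C}\epsilon_j\epsilon_{j+1})$ in $C^2$, with $C$ independent of $N$.

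The form $\omega[\psi]-\sum(\alpha_j'+\alpha_j'')$ is smooth and closed. Write it as $\bar\psi(\omega[1]-b)\psi$. By (6.1), for $N$ large enough,
$$|\partial^\alpha b|\lesssim w_1^{-2}(1+|x|)^{-3}\qquad(|\alpha|\le2).\tag{6.2}$$

**• Restoring conformality.** The Beltrami coefficient $\mu$ of the metric $|\omega[1]-b|^2$ is smooth and also satisfies (6.2). Let $\chi$ be the principal solution of $\bar\partial\chi=\mu\,\partial\chi$. It is given by $\bar\partial\chi=(1-\mu\mathcal S)^{-1}\mu$ and $\partial\chi=1+\mathcal S\bar\partial\chi$, where $\mathcal S$ is the Beurling transform [2, Ch. 5].

The operator $\mathcal S$ is bounded on $W^{2,p}$. It is also bounded on $L^p((1+|x|)^pdx)$, because this is a Muckenhoupt weight for $p>2$. So $\chi$ is a smooth bi-Lipschitz diffeomorphism with
$$\|\nabla\chi-I\|_{W^{2,p}}+\|(1+|x|)(\nabla\chi-I)\|_p\lesssim w_1^{-2}.\tag{6.3}$$

At each point, $(\omega[1]-b)\circ(\nabla\chi)^{-1}$ is a conformal linear map close to $\omega[1]$. It therefore equals $\bar a\,\omega[1]\,a$ for a unique quaternion $a$ near $1$, which depends smoothly on $(b,\nabla\chi)$.

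Set $\tilde\psi=(a\psi)\circ\chi^{-1}\in H^1$. Then $\chi^*\omega[\tilde\psi]=\bar\psi(\omega[1]-b)\psi$ is closed. Hence $\mathcal D\tilde\psi=(1-V)\tilde\psi$ with $V$ smooth and real. Comparing $(\mathcal D\tilde\psi)\tilde\psi^{-1}$ with $(\mathcal D\psi)\psi^{-1}=1-V^\circ+g\psi^{-1}$, we find
$$|V\circ\chi-V^\circ|\lesssim\frac{|g|}{|\psi|}+|\nabla a|+(w_1+|x|)\big(|a-1|+|\nabla\chi-I|\big).$$
By (6.2) and (6.3), the right-hand side tends to zero in $L^p$ as $w_1\to\infty$. So $\|V\|_p<\delta$ for large $w_1$. Since $p>2$, the operator $H(0,V)$ is self-adjoint on $H^1$, and $\tilde\psi$ is the required eigenfunction. ∎
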